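\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Borel--Cantelli lemmas for horocycles and lattice orbits]{Borel--Cantelli lemmas for horocycle flows and the Diophantine exponent of lattice orbits in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in $\SL_2(\R)$, acting linearly on the plane. We consider how close $\gamma u$ can come to a target $v$ when $\|\gamma\|\le T$. For typical $u$ and $v$ a volume count suggests the distance $T^{-1/2}$, while the results of Laurent and Nogueira and of Kelmer reach $T^{-1/3}$.

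We show that $1/2$ is the correct exponent for every lattice. For every $v\ne0$, every decreasing $\psi$ and almost every $u$, the inequality $|\gamma u-v|<\psi(\|\gamma\|)$ has infinitely many solutions if and only if $\int^\infty\psi^2=\infty$, and we give an asymptotic formula for their number. The exponent is also $1/2$ for every dense orbit and almost every target. The proofs rest on an estimate for the returns of small sets under the horocycle flow. It also shows that, for the time one horocycle map, nested balls about any point form a Borel--Cantelli sequence as soon as the sum of their measures diverges.
\end{abstract}

\maketitle

\section{Introduction}

Let $(A_n)$ be events in a probability space $(X,\mu)$. The two Borel--Cantelli lemmas say that
\begin{itemize}
\item[(1)] when $\sum\mu(A_n)$ converges, almost no point belongs to infinitely many $A_n$;
\item[(2)] when the sum diverges and the events are independent, the number of $j\le n$ with $z\in A_j$ is almost surely asymptotic to $\sum_{j\le n}\mu(A_j)$.
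\end{itemize}
In the shrinking target problem, $A_n$ is the event that an orbit lies in a small ball $B_n$ at time $n$, and one looks for a substitute for independence. The targets are called Borel--Cantelli (BC) if almost every orbit hits infinitely many of them, and strongly Borel--Cantelli (SBC) if the asymptotic formula in (2) holds.

Such results are known for many hyperbolic systems. We mention Philipp~\cite{Ph} for expanding interval maps, Chernov and Kleinbock~\cite{CK} for Gibbs measures, Dolgopyat~\cite{Do} for partially hyperbolic maps and Maucourant~\cite{Ma} for geodesic flows. Fayad~\cite{Fa} showed that mixing alone is not enough.

Haydn, Nicol, Persson and Vaienti~\cite{HNPV} treat non-uniformly hyperbolic maps. They cut the variance of the number of hits at a lag which depends on the target. Long lags are controlled by decay of correlations for smoothed indicator functions. Short lags are controlled by a bound on short returns, valid once exceptional centres have been discarded. To reach targets of measure $1/n$ they need exponential decay.

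Horocycle flows have zero entropy and mix only polynomially. Results for unipotent flows have been obtained for neighbourhoods of cusps by Athreya and Margulis~\cite{AM}, and for targets invariant under a maximal compact subgroup by Kelmer~\cite{Ke2} and by Kelmer and Yu~\cite{KY}. Small balls in the phase space are of neither type.

The problem for balls is dual to a question in Diophantine approximation. Let $\Gamma$ be a lattice in $\SL_2(\R)$ and $u,v\in\R^2\setminus\{0\}$. Write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator norm. Define $\omega(u,v)$ as the supremum of those $\omega$ for which
\[
|\gamma u-v|<\|\gamma\|^{-\omega}
\]
has infinitely many solutions $\gamma\in\Gamma$. The uniform exponent $\hat\omega(u,v)$ is the supremum of those $\omega$ for which $\|\gamma\|\le T$, $|\gamma u-v|<T^{-\omega}$ is solvable for all large $T$. By Ledrappier~\cite{Le} and Nogueira~\cite{No}, a dense orbit has about $T$ points $\gamma u$ with $\|\gamma\|\le T$ in a fixed disc away from the origin. One therefore expects both exponents to be $1/2$ for typical pairs.

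Laurent and Nogueira~\cite{LN} considered $\Gamma=\SL_2(\Z)$ and $u$ of irrational slope. They proved that $\omega(u,v)\ge1/3$ for all $v$ and that $\omega(u,v)\le1/2$ for almost all $v$. They computed the exponents for targets of rational slope, and left the generic value open.

Maucourant and Weiss~\cite{MW} obtained smaller lower bounds for general lattices from effective equidistribution. Ghosh, Gorodnik and Nevo~\cite{GGN} studied the problem on general homogeneous spaces. Their spectral method gives the optimal exponent for many actions, but not for this one.

Kelmer~\cite{Ke1} showed that $1/3\le\hat\omega(u,v)\le\omega(u,v)\le1/2$ for every $v$ and almost every $u$ if $\Gamma$ has no exceptional eigenvalues, with a weaker lower bound otherwise. As far as we know, the generic exponent has not been determined for any lattice.

In this note we determine it for all lattices. For every $v\ne0$, every non-increasing $\psi\to0$ with $\int^\infty\psi^2=\infty$ and almost every $u$, we prove that
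\begin{equation}\label{e:main}
\#\{\gamma\in\Gamma:\|\gamma\|\le T,\ |\gamma u-v|<\psi(\|\gamma\|)\}\sim\frac{2\pi}{V|u||v|}\int_1^T\psi(t)^2\dd t ,
\end{equation}
where $V$ is the covolume of $\Gamma$. If the integral converges there are only finitely many solutions. In particular $\hat\omega=\omega=1/2$ (Corollaries~\ref{c:count} and~\ref{c:exp}). Theorem~\ref{t:map} solves the shrinking target problem for the time one horocycle map at every centre. Theorem~\ref{t:fixed} shows that $\omega(u,v)=1/2$ for \emph{every} dense orbit $\Gamma u$ and almost every $v$.

We follow the plan of~\cite{HNPV}: discard an exceptional part of the target, then treat short and long returns separately. The new point is that returns can be counted without loss. A return of a disc of radius $\delta$ after a time of order $S$ is an element of $\Gamma$ which maps the disc across itself, with an overlap of area $O(\delta^2/S)$. After conjugation by the geodesic flow, all these elements have norm $O(\delta S)$. Apart from a contribution of the cusps, there are thus $O(\delta^2S^2)$ of them. The total overlap is $O(S\delta^4)$, as independence would predict. The size of the spectral gap plays no role.

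Renormalising horocycles by the geodesic flow is of course classical. So are lattice point counts in Bruhat coordinates~\cite{Go}, and Margulis' method of deducing such counts from mixing, see~\cite{EM}.

\section{Assumptions}

We assume only that $\Gamma$ is a lattice in $G=\SL_2(\R)$. In this section we fix notation and list the properties of $\Gamma$ that will be used. Constants implied by $O$, $\ll$ and $\asymp$ may depend on $\Gamma$. Put
\[
h_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
n_\xi=\begin{pmatrix}1&0\\ \xi&1\end{pmatrix},\quad
\Delta_x=\begin{pmatrix}x&0\\0&1/x\end{pmatrix},\quad
\sigma(w)=\begin{pmatrix}w_1&0\\w_2&1/w_1\end{pmatrix}.
\]
The entries of the matrix under discussion are called $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$. A matrix $g$ with $a>0$ is uniquely of the form $\sigma(w)h_t$, and then $w=ge_1$. We normalise Haar measure as $\dd w\dd t=|b|^{-1}\dd a\dd b\dd d$. The Haar or Lebesgue measure of a set $A$ is written $|A|$.

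Let $V$ be the volume of $X=\Gamma\backslash G$, so that $V=\pi^2/6$ for $\SL_2(\Z)$. Let $\mu$ be the invariant probability measure on $X$ and $E(\phi)=\int\phi\dd\mu$. Distances in $X$ come from a left invariant Riemannian metric on $G$. The horocycle flow is $z\mapsto zh_t$. It is mixing, and consequently $\Gamma$ acts ergodically on $\R^2$.

For a Borel set $A\subset G$ put $N_A(\Gamma g)=\#\{\gamma\in\Gamma:\gamma g\in A\}$. Unfolding gives
\begin{equation}\label{e:unfold}
E(N_A)=\frac{|A|}V,\qquad E(N_AN_{A'})=\frac1V\sum_{\eta\in\Gamma}|A\cap\eta^{-1}A'|.
\end{equation}

We describe the cusps by vectors. Let $\lambda^\perp$ denote the linear form $w\mapsto\det(\lambda,w)$. If a non-zero vector has a non-trivial stabiliser in $\Gamma$, this stabiliser is $\{1+j\lambda\lambda^\perp:j\in\Z\}$ for a multiple $\lambda$ of the vector, unique up to sign. These \emph{cusp vectors} $\lambda$ form a $\Gamma$-invariant set $\Lambda$. It is empty if $X$ is compact, and it is the set of primitive integer vectors if $\Gamma=\SL_2(\Z)$. Shimizu's lemma~\cite{Sh} states that
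\begin{equation}\label{e:shimizu}
|\det(\lambda,\lambda')|\ge1\qquad(\lambda,\lambda'\in\Lambda,\ \lambda'\ne\pm\lambda).
\end{equation}
Comparing with two fixed independent cusp vectors, we see that $|\lambda|\ge c_0>0$ on $\Lambda$.

The \emph{height} $H(g)$ is the supremum of $1$ and the numbers $|g^{-1}\lambda|^{-1}$, $\lambda\in\Lambda$. It is a function on $X$ with compact sublevel sets. Call $\lambda$ \emph{short} for $g$ if $|g^{-1}\lambda|<1$. By \eqref{e:shimizu} a short vector is unique up to sign. Call $\eta\in\Gamma$ \emph{cuspidal} for $(g,g')$ if it maps a vector $\lambda$ short for $g$ to a vector $\lambda'$ short for $g'$. The cuspidal elements form at most two progressions
\begin{equation}\label{e:prog}
\{\eta_0+j\lambda'\lambda^\perp:j\in\Z\}.
\end{equation}

For an interval $J=[\xi_J,\xi_J+\rho)$ put $y_J=n_{\xi_J}\Delta_{1/\sqrt\rho}$, so that
\begin{equation}\label{e:yJ}
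y_J^{-1}\lambda=\bigl(\sqrt\rho\,\lambda_1,\ (\lambda_2-\xi_J\lambda_1)/\sqrt\rho\,\bigr).
\end{equation}

Every lattice has the following three properties.
\begin{itemize}
\item[(A)] There are $\tau>0$ and $l\ge1$ such that for $\phi,\phi'\in C_c^\infty(X)$ and $y\in G$,
\[
\Bigl|\int\phi(zy)\phi'(z)\dd\mu(z)-E(\phi)E(\phi')\Bigr|\ll\|y\|^{-\tau}\|\phi\|_{C^l}\|\phi'\|_{C^l}.
\]
Derivatives are taken along left invariant vector fields.

\item[(B)] For $g,g'\in G$ and $R\ge1$, the inequality $\|g'^{-1}\eta g\|\le R$ has $O(R^2)$ solutions $\eta\in\Gamma$ which are not cuspidal for $(g,g')$. If $H(g)\le H_0$, it has $O_{H_0}(R^2)$ solutions altogether.

\item[(C)] There are $0<\kappa<1$ and $C_1\ge1$ for which the following holds. Let $J,J'$ be intervals as above, of lengths $\rho,\rho'$. Let $\theta\in[1/2,2]$ and $S>0$, and let $L$ be an interval on which $S\le|b|\le2S$. Suppose that
\[
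M\ge\max\{H(y_J),H(y_{J'}),(S\rho)^{-1},(S\rho')^{-1}\},\qquad R=S\sqrt{\rho\rho'}.
\]
Then
\[
\#\Bigl\{\eta\in\Gamma:b\in L,\ \frac{\theta-a}b\in J,\ \frac{d-\theta^{-1}}b\in J'\Bigr\}
=\frac{\rho\rho'}V\int_L|b|\dd b+O(M^{C_1}R^{2-\kappa}).
\]
\end{itemize}

\begin{remark}
Property (A) is the usual decay of matrix coefficients, see~\cite{Ra} and~\cite[Section~3]{KM}. Properties (B) and (C) are of a familiar kind, but we need them uniformly in the base points, so we prove them in the Appendix.
\end{remark}

\section{Short return times}

Let $D(\delta)$ be the open disc of radius $\delta$ about $e_1$. Suppose that $\eta\in G$ maps $w=x(1,\xi)$ to $w'=x'(1,\xi')$, where $x,x'>0$. Multiplying out, we find that $\eta\sigma(w)=\sigma(w')h_{b/(xx')}$ and, if $b\ne0$,
\begin{equation}\label{e:slopes}
\xi=\frac{x'/x-a}{b},\qquad \xi'=\frac{d-x/x'}{b}.
\end{equation}
The linear map $w\mapsto(x,x')$ has Jacobian $|b|$.

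Let $\delta'\le\delta\le1/4$, and take Borel sets $D\subset D(\delta)$, $D'\subset D(\delta')$ and $I,I'\subset\R$. Put $A=\sigma(D)h_I$, $A'=\sigma(D')h_{I'}$ and $\Omega(s)=|I\cap(I'-s)|$. For $b\neq0$ we obtain
\begin{equation}\label{e:W}
W(\eta):=|A\cap\eta^{-1}A'|=\frac1{|b|}\iint1_D(w)1_{D'}(w')\,\Omega\Bigl(\frac b{xx'}\Bigr)\dd x\dd x',
\end{equation}
where $w,w'$ are determined by \eqref{e:slopes}. In particular
\begin{equation}\label{e:Wup}
W(\eta)\le4\delta\delta'|I|/|b|.
\end{equation}
Thus $|b|$ measures the return time. We now count the returns. Put $g_\delta=\Delta_{1/\sqrt\delta}$.

\begin{lemma}\label{l:short}
Let $S\ge1$, and suppose that $\delta'=\delta$ or $S\ge1/\delta'$. Among the $\eta\in\Gamma$ with $|b|\le S$ and $\eta D(\delta)\cap D(\delta')\ne\emptyset$, there are $O(S)$ which are cuspidal for $(g_\delta,g_{\delta'})$ and $O(1+S^2\delta\delta')$ which are not.
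\end{lemma}

\begin{proof}
Take $w\in D(\delta)$ with $w'=\eta w\in D(\delta')$. The identities
\[
aw_1=w_1'-bw_2,\qquad dw_1'=w_1+bw_2',\qquad cw_1=w_2'-dw_2
\]
give $|a|\ll1+S\delta$, $|d|\ll1+S\delta'$ and $|c|\ll\delta(1+S\delta')$. So $\|\eta\|\ll S$. The step of a progression \eqref{e:prog} has norm at least $c_0^2$, which proves the first claim.

For the second claim we may assume that $S\ge1/\delta'$, increasing $S$ if $\delta=\delta'$. Then every entry of
\[
g_{\delta'}^{-1}\eta g_\delta=\begin{pmatrix}a\sqrt{\delta'/\delta}&b\sqrt{\delta\delta'}\\ c/\sqrt{\delta\delta'}&d\sqrt{\delta/\delta'}\end{pmatrix}
\]
is $O(S\sqrt{\delta\delta'})$, and (B) applies.
\end{proof}

\section{Targets of radius $r(t)$ with $\int r^2=\infty$}

Let $r\colon[1,\infty)\to(0,1/4]$ be non-increasing with limit $0$. Define
\[
A^\pm(T)=\{\sigma(w)h_{\pm t}:1\le t<T,\ w\in D(r(t))\}.
\]
The function $N_{A^\pm(T)}$ counts the crossings of a horocycle through a shrinking transversal disc.

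\begin{thm}\label{t:sbc}
If $\int_1^\infty r^2<\infty$, then $N_{A^\pm(\infty)}$ is finite $\mu$ a.e. Otherwise, for either sign and $\mu$ a.e.\ $z$,
\[
N_{A^\pm(T)}(z)\sim\frac\pi V\int_1^Tr(t)^2\dd t\qquad(T\to\infty).
\]
\end{thm}

\begin{remark}
The discs are centred at the identity coset. Since $\Gamma$ may be conjugated, this is an arbitrary point of $X$. It may lie on a closed horocycle, in which case the crossings come in clusters. We remove the part of the target that causes large clusters.
\end{remark}

\begin{proof}
The first statement follows from \eqref{e:unfold}. Conjugation by $\mathrm{diag}(1,-1)$ exchanges the two signs, so we consider $A^+$.

\smallskip\noindent\emph{Reduction to blocks.}
Fix $q\in(1,2]$, on which constants may now depend. Put $T_k=q^k$ and $I_k=[T_k,T_{k+1})$. Let $\delta_k\le1/4$ be non-increasing with limit $0$, and put
\[
A_k=\sigma(D(\delta_k))h_{I_k},\qquad p_k=T_k\delta_k^2,\qquad P_n=1+\sum_{k\le n}p_k .
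\]
We shall prove that if $P_n\to\infty$, then
\begin{equation}\label{e:block}
\sum_{k\le n}N_{A_k}\sim\frac{\pi(q-1)}VP_n\qquad\mu\text{ a.e.}
\end{equation}
This suffices. Indeed, for $T\in I_n$, monotonicity gives
\[
\sum_{k\le n}|I_k|r(T_k)^2\le q\int_1^Tr^2+O(1),\qquad
\sum_{k<n}|I_k|r(T_{k+1})^2\ge\frac1q\int_1^Tr^2-O(1).
\]
We apply \eqref{e:block} with $\delta_k=r(T_k)$ and with $\delta_k=r(T_{k+1})$, and let $q\to1$ along a sequence.

The indices with $p_k<k^{-2}$, and any finite set of indices, contribute a function with finite integral to the left side of \eqref{e:block}. We omit them from all sums over blocks. So we may assume that $\delta_k$ is small and that $T_k\delta_k\ge1$.

\smallskip\noindent\emph{Trimming the targets.}
Put
\[
\kappa_1=\frac{\kappa}{8C_1},\qquad Y_k=P_k^{\kappa_1/(C_1+2)},\qquad \rho_k=(\delta_k/Y_k)^2 .
\]
We drop the index $k$, and later use primes for a second index $k'\ge k$. Note that $Y'\ge Y\ge1$ and $\rho'\le\rho$.

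Divide $\R$ into half-open intervals $J$ of length $\rho$, and call $J$ good if $H(y_J)\le Y$. Let $F_J$ be the set of $x$ such that $x(1,\xi)\in D(\delta)$ for all $\xi\in J$. Define
\[
D^*=\bigcup_{J\text{ good}}\{x(1,\xi):x\in F_J,\ \xi\in J\},\qquad A^*=\sigma(D^*)h_I,\qquad N^*=N_{A^*}.
\]
We claim that
\begin{equation}\label{e:trim}
|D(\delta)\setminus D^*|\ll\delta^2/Y^2 .
\end{equation}
A point of $D(\delta)\setminus D^*$ with slope in a good interval is within $2\rho$ of the boundary of the disc. Such points have area $O(\delta\rho)$, which is acceptable.

If a slope $\xi\in[-2\delta,2\delta]$ lies in a bad interval, then \eqref{e:yJ} provides $\lambda\in\Lambda$ with
\[
|\lambda_1|<1/\delta,\qquad|\lambda_2-\xi\lambda_1|<2\delta/Y^2.
\]
As $\delta$ is small, $|\lambda_1|\ge c_0/2$ and $\lambda_2/\lambda_1=O(\delta)$. By \eqref{e:shimizu} there are $O(1+\delta Q^2)$ such vectors with $Q\le|\lambda_1|<2Q$. Each accounts for a set of slopes of length $O(\delta/(Y^2Q))$. Summing over dyadic $Q$ with $1\ll Q\le1/\delta$ gives the total length $O(\delta/Y^2)$. This proves \eqref{e:trim}.

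We also have
\begin{equation}\label{e:away}
|\det(\lambda,w)|\gg\delta/Y^2\qquad\text{if $w\in D^*$ and $\lambda$ is short for $g_\delta$.}
\end{equation}
To see this, let the slope $\xi$ of $w$ lie in the good interval $J$. Since $|\lambda_1|<\delta^{-1/2}$, we have $\sqrt\rho\,|\lambda_1|\le1/(4Y)$. So \eqref{e:yJ} gives $|\lambda_2-\xi_J\lambda_1|\ge3\sqrt\rho/(4Y)$. Replacing $\xi_J$ by $\xi$ changes the left side by at most $\rho|\lambda_1|\le\sqrt\rho/(4Y)$. Finally $\sqrt\rho/Y=\delta/Y^2$.

\smallskip\noindent\emph{Long returns.}
Let $k\le k'$, and let $W$ and $\Omega$ belong to the pair $A^*,A'^*$. We show that for every $S>0$,
\begin{equation}\label{e:long}
\sum_{\eta:\,S\le|b|<2S}W(\eta)=m(S)+O\bigl(\delta^2\delta'^2\,TS\,M^{C_1}R^{-\kappa}\bigr),
\end{equation}
where $M=\max\{Y',(S\rho')^{-1}\}$, $R=S\sqrt{\rho\rho'}$ and
\[
m(S)=\frac{\rho\rho'}V\sum_{J,J'\text{ good}}\int_{F_J}\int_{F_{J'}}\int_{S\le|b|<2S}\Omega\Bigl(\frac b{xx'}\Bigr)\dd b\dd x'\dd x .
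\]
Insert \eqref{e:W} and fix $J,J'$, $x\in F_J$ and $x'\in F_{J'}$. By \eqref{e:slopes}, we have to sum the weight $\Omega(b/(xx'))/|b|$ over the elements counted in (C), with $\theta=x'/x$. The function $\Omega$ is unimodal and at most $|I|\le T$. So on each of the two intervals $S\le\pm b<2S$, the weight has supremum and total variation $O(T/S)$. Partial summation with (C) gives the main term, with an error $O(TS^{-1}M^{C_1}R^{2-\kappa})$. Since $\sum_{J,J'}|F_J||F_{J'}|\ll\delta^2\delta'^2/(\rho\rho')$, we get \eqref{e:long}.

The numbers $m(S)$ are non-negative. Moreover $\int\Omega=|I||I'|$ and $|D^*|=\sum_J\rho\int_{F_J}x\dd x$, so
\begin{equation}\label{e:msum}
\sum_{i\in\Z}m(2^iS)=|A^*||A'^*|/V .
\end{equation}

\smallskip\noindent\emph{The variance of one block.}
Let $k=k'$. We split $\sum_\eta W(\eta)$ into the part $\mathrm I$ where $|b|<1/\rho$ and the remaining part $\mathrm{II}$.

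In $\mathrm I$ we begin with the elements cuspidal for $(g_\delta,g_\delta)$. For fixed $w\in D^*$, the points $\eta w$ lie in at most two arithmetic progressions, whose steps have length $|\det(\lambda,w)||\lambda|\gg\delta/Y^2$ by \eqref{e:away}. Only $O(Y^2)$ of these points are in $D(\delta)$. So the cuspidal elements contribute $O(Y^2p)$.

By Lemma~\ref{l:short}, there are $O(1)$ other contributing elements with $|b|\le1/\delta$, and each gives at most $|A^*|\ll p$. For $S\ge1/\delta$, the non-cuspidal elements with $S\le|b|<2S$ contribute $O(S^2\delta^2\cdot p/S)$, by Lemma~\ref{l:short} and \eqref{e:Wup}. Summing over dyadic $S\le1/\rho$, we conclude that $\mathrm I\ll Y^2p$.

In $\mathrm{II}$ we use \eqref{e:long} with $S=2^i/\rho$, $i\ge0$. Here $M=Y$ and $R=S\rho$, and only $S\ll T$ occurs. The errors add up to
\[
\ll Y^{C_1+2}\,p\sum_{S\ll T}(S\delta^2)^{1-\kappa}\ll Y^{C_1+2}p^{2-\kappa}.
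\]
Put $f(p)=p^{1/2}+p^{1-\kappa_1}$. From \eqref{e:unfold} and \eqref{e:msum} we get
\begin{equation}\label{e:var}
\Var(N^*)\ll Y^{C_1+2}(p+p^{2-\kappa})\ll Y^{C_1+2}f(p)^2 .
\end{equation}

\smallskip\noindent\emph{The covariance of two blocks.}
Suppose that $T'\ge4T$. Then $\Omega$ is supported in $[T'/2,2T']$, so only $|b|\asymp T'$ occurs. Lemma~\ref{l:short} and \eqref{e:Wup} give
\[
E(N^*N'^*)\ll(T'+T'^2\delta\delta')\frac{T\delta\delta'}{T'}=\sqrt{pp'T/T'}+pp'.
\]
On the other hand, we may apply \eqref{e:long} to the boundedly many dyadic ranges with $S\asymp T'$. There $M\ll Y'^2(1+1/p')$ and $R\gg Y'^{-2}\sqrt{pp'T'/T}$. Hence
\[
|\Cov(N^*,N'^*)|\ll pp'Z,\qquad Z=Y'^{\,2C_1+2}(1+1/p')^{C_1}(pp'T'/T)^{-\kappa/2}.
\]
We combine the two bounds and use $\min\{1,Z\}\le Z^{1/(4C_1)}$. This gives
\[
\Cov(N^*,N'^*)\ll\sqrt{pp'T/T'}+Y'(pp')^{1-\kappa_1}(1+1/p')^{1/4}(T/T')^{\kappa_1}.
\]
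As $\kappa_1\le1/8$, we have $p'^{\,1-\kappa_1}(1+1/p')^{1/4}\ll f(p')$. Therefore
\begin{equation}\label{e:cov}
\Cov(N^*_k,N^*_{k'})\ll Y_{k'}^{C_1+2}f(p_k)f(p_{k'})\,q^{-\kappa_1(k'-k)}.
\end{equation}
When $T\le T'<4T$ the same upper bound follows from \eqref{e:var} and the Cauchy--Schwarz inequality.

\smallskip\noindent\emph{Conclusion.}
Let $S_n=\sum_{k\le n}N_k^*$. Summing \eqref{e:cov},
\[
\Var(S_n)\ll Y_n^{C_1+2}\sum_{k\le n}f(p_k)^2\ll P_n^{\kappa_1}P_n^{2-2\kappa_1}=P_n^{2-\kappa_1}.
\]
By \eqref{e:trim}, $E(N_{A_k}-N_k^*)\ll p_k/Y_k^2$. The series $\sum p_k/(Y_k^2P_k)$ converges, because $Y_k$ is a positive power of $P_k$. By Kronecker's lemma, $\sum_{k\le n}(N_{A_k}-N_k^*)$ is $o(P_n)$, both almost everywhere and in the mean. In particular $E(S_n)\sim\pi(q-1)P_n/V$.

For each $j$, consider the smallest and the largest $n$ with $j^{2/\kappa_1}\le P_n<(j+1)^{2/\kappa_1}$, if there are any. At these indices Chebyshev's inequality gives
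\[
\mu\{|S_n-E(S_n)|>\epsilon P_n\}\ll\epsilon^{-2}j^{-2}.
\]
So $S_n\sim E(S_n)$ almost everywhere along them. Since $S_n$ is monotone, the same holds along all $n$. This proves \eqref{e:block}.
\end{proof}

\subsection{Applications of Theorem~\ref{t:sbc}}

From now on $\psi$ is a bounded, positive, non-increasing function on $(0,\infty)$ with limit $0$.

\smallskip\noindent{\it Lattice orbits in the plane.}

\begin{cor}\label{c:count}
Let $v\ne0$. If $\int^\infty\psi^2<\infty$, then for almost every $u$ the inequality $|\gamma u-v|<\psi(\|\gamma\|)$ has finitely many solutions $\gamma\in\Gamma$. Otherwise \eqref{e:main} holds for almost every $u$.
\end{cor}

\begin{proof}
Conjugating $\Gamma$ by a rotation and dividing $u,v,\psi$ by $|v|$, we may take $v=e_1$. For almost every $g\in G$, Theorem~\ref{t:sbc} holds at $\Gamma g$ for all the functions $r(t)=\min\{\psi(\alpha t),1/4\}$ with $\alpha>0$ rational. Let $u=ge_1$. If $\gamma g=\sigma(w)h_t$, then $w=\gamma u$ and
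\[
\gamma=\sigma(w)g^{-1}+t\,wu^\perp .
\]
So $\|\gamma\|\sim|t||u|$ as $w\to e_1$ and $|t|\to\infty$.

Take rationals $0<\alpha<|u|<\alpha'$. With finitely many exceptions, independent of $T$, each solution with $\|\gamma\|\le T$ satisfies $|t|<T/\alpha$ and $|w-e_1|<\psi(\alpha|t|)$. Likewise each $\gamma$ with $|t|<T/\alpha'$ and $|w-e_1|<\psi(\alpha'|t|)$ is such a solution. This settles the convergent case. In the divergent case the two counts, over both signs of $t$, are asymptotic to
\[
\frac{2\pi}{V\alpha}\int_1^T\psi^2\qquad\text{and}\qquad\frac{2\pi}{V\alpha'}\int_1^T\psi^2 .
\]
Let $\alpha$ and $\alpha'$ tend to $|u|$.
\end{proof}

\begin{cor}\label{c:exp}
For every lattice, every $v\ne0$ and almost every $u$,
\[
\hat\omega(u,v)=\omega(u,v)=1/2.
\]
\end{cor}

\begin{proof}
Take $\psi(t)=\min\{1,t^{-\omega}\}$ with $\omega>0$ rational. If $\omega>1/2$ there are finitely many solutions. If $\omega<1/2$, their number is asymptotic to a constant times $T^{1-2\omega}$. So for all large $T$ there is a solution with $T/2<\|\gamma\|\le T$. Hence $\hat\omega(u,v)\ge1/2\ge\omega(u,v)$. Finally $\hat\omega(u,v)\le\omega(u,v)$ when $v\notin\Gamma u$, which is the case for almost every $u$.
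\end{proof}

\noindent{\it Horocycle flows.}

\begin{cor}
Let $z_0\in X$. For $\mu$ a.e.\ $z$, the set $\{t>0:\dist(zh_t,z_0)<\psi(t)\}$ is unbounded if $\int^\infty\psi^2=\infty$ and bounded otherwise. Moreover
\[
\lim_{T\to\infty}\frac{\log\min_{0\le t\le T}\dist(zh_t,z_0)}{\log T}=-\frac12 .
\]
\end{cor}

\begin{proof}
After a conjugation, $z_0$ is the identity coset. Let $z=\Gamma g$. If $\gamma g=\sigma(w)h_{-t}$ with $w\in D(1/4)$, then $\dist(zh_t,z_0)\ll|w-e_1|$. Conversely, if $\dist(zh_t,z_0)$ is small, then $\gamma g=\sigma(w)h_{-t'}$ for some $\gamma$, with $|w-e_1|+|t-t'|\ll\dist(zh_t,z_0)$. So the first claim follows from Theorem~\ref{t:sbc}. The second follows by taking powers of $t$, as in Corollary~\ref{c:exp}.
\end{proof}

\section{Nested balls $(B_n)$ with $\sum\mu(B_n)=\infty$ for the time one map}

We turn to discrete time, where a ball of radius $r$ has measure comparable to $r^3$.

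\begin{thm}\label{t:map}
Let $z_0\in X$ and let $r_n>0$ be non-increasing. The set of $z$ with $\dist(zh_n,z_0)<r_n$ for infinitely many $n\in\mathbb N$ has full measure if $\sum r_n^3=\infty$, and measure zero otherwise.
\end{thm}

\begin{remark}\label{r:pz}
Here and in the next section we use the following consequence of the Paley--Zygmund inequality. Let $S_n\ge0$ be an increasing sequence of functions on a finite measure space, with $\int S_n\to\infty$ and $\int S_n^2\ll(\int S_n)^2$. Then $\sup_nS_n=\infty$ on a set of positive measure.
\end{remark}

\begin{proof}
The convergent case is the first Borel--Cantelli lemma. As in~\cite{Fa,HNPV}, the set in question is mapped into itself by $h_1$, because the balls are nested. By ergodicity it is enough to show that its measure is positive. We may take $z_0$ to be the identity coset.

Let $T_k=2^k$ and $\delta_k=\min\{\epsilon r_{2T_k},T_k^{-1/3}\}$, with a small constant $\epsilon>0$. Then $p_k=T_k\delta_k^3\le1$ and $\sum p_k=\infty$. We keep only large indices of one parity with $p_k\ge k^{-2}$, in such a way that the sum still diverges. Put
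\[
I_k=-\bigcup_{T_k\le n<2T_k}[n,n+\delta_k),\qquad A_k=\sigma(D(\delta_k))h_{I_k}.
\]
Then $|A_k|=\pi p_k$. If $N_{A_k}(z)>0$, then $\dist(zh_n,z_0)<r_n$ for some $n\in[T_k,2T_k)$.

Let $k\le k'$. Now $\Omega(s)\ll T\delta'$, and $\Omega(s)=0$ unless $s$ is within $\delta$ of an integer. In \eqref{e:W} the variable $x'$ ranges over an interval of length $2\delta'$, on which $s=b/(xx')$ has derivative of size $\asymp|b|$. So for each $x$, the $x'$ which contribute have measure $O((1+|b|\delta')\delta/|b|)$. It follows that
\[
W(\eta)\ll\frac{T\delta^2\delta'}{|b|}\Bigl(\delta'+\frac1{|b|}\Bigr).
\]

If $k=k'$, Lemma~\ref{l:short} shows that the elements with $|b|\le1$ contribute $O(p)$. Summing over dyadic $S$ with $1\le S\ll T$, it shows that the others contribute
\[
\ll\sum_S(S+S^2\delta^2)\frac pS\Bigl(\delta+\frac1S\Bigr)\ll p\,(1+\delta\log T+T\delta^3)\ll p .
\]
If $k<k'$, then $T'\ge4T$, and only $|b|\asymp T'\ge1/\delta'$ occurs. So
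\[
\sum_\eta W(\eta)\ll(T'+T'^2\delta\delta')\frac{T\delta^2\delta'^2}{T'}\le\sqrt{pp'T/T'}+pp'.
\]
By \eqref{e:unfold}, the second moment of $\sum_{k\le n}N_{A_k}$ is $O(\sum_{k\le n}p_k+(\sum_{k\le n}p_k)^2)$. Remark~\ref{r:pz} completes the proof.
\end{proof}

\section{A fixed orbit and almost every target}

We now fix $u$ and let $v$ vary. The orbit $\Gamma u$ is dense exactly when $u$ is not parallel to a cusp vector. We say that $u$ is \emph{badly approximable} if $|\lambda||\det(\lambda,u)|$ is bounded below by a positive constant on $\Lambda$. For $\SL_2(\Z)$ this is the usual condition on the slope. If $X$ is compact, it holds for all $u\neq0$.

\begin{thm}\label{t:fixed}
Let $u\ne0$.
\begin{itemize}
\item[(a)] If $\int^\infty\psi^2<\infty$, then for almost every $v$ the inequality $|\gamma u-v|<\psi(\|\gamma\|)$ has finitely many solutions.
\item[(b)] If $u$ is not parallel to a cusp vector, then for almost every $v$
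\[
\liminf_{\|\gamma\|\to\infty}\|\gamma\|^{1/2}|\gamma u-v|=0\qquad\text{and}\qquad\omega(u,v)=1/2 .
\]
\item[(c)] If $u$ is badly approximable and $\int^\infty\psi^2=\infty$, then for almost every $v$ the inequality in (a) has infinitely many solutions.
\end{itemize}
\end{thm}

\begin{remark}
Part (a) is the easy half, and is essentially in~\cite{LN} for $\SL_2(\Z)$. Part (b) shows that the upper bound of~\cite{LN} is attained for every irrational slope, Liouville slopes included.
\end{remark}

After a rotation and a scaling we have $u=e_1$. We use the theorem of Furstenberg~\cite{Fu} and of Dani and Smillie~\cite{DS}: if the horocycle through $z$ is not periodic, then $T^{-1}\int_0^T\phi(zh_{\pm t})\dd t\to E(\phi)$ for all $\phi\in C_c(X)$.

\begin{prop}\label{p:fixed}
Suppose that $e_1$ is not parallel to a cusp vector, and put $T_k=2^k$. Let $\mathcal K\subset\mathbb N$ be a set on which $H(\Delta_{\sqrt{T_k}})$ is bounded. Let $(\delta_k)_{k\in\mathcal K}$ be non-increasing with $\sum_{k\in\mathcal K}T_k\delta_k^2=\infty$. Then there is a set of $v$ of positive measure such that, for infinitely many $k\in\mathcal K$, some $\gamma\in\Gamma$ satisfies $\|\gamma\|\asymp T_k$ and $|\gamma e_1-v|<\delta_k$.
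\end{prop}

\begin{proof}
Constants may depend on the bound for the heights. Put $p_k=T_k\delta_k^2$. Replacing $\delta_k$ by $\min\{\delta_k,T_k^{-1/2}\}$ and omitting indices, we may assume that $k$ is large and $k^{-2}\le p_k\le1$. Let $U=D(1/4)$ and
\[
\Gamma_k=\Gamma\cap\sigma(U)h_{[T_k,2T_k)} .
\]
If $\gamma=\sigma(w)h_t$ and $\gamma'=\sigma(w')h_{t'}$, with $w,w'\in U$ and $|t-t'|\le1$, then $\gamma'\gamma^{-1}$ lies in a fixed compact set. Hence, for every interval $L$,
\begin{equation}\label{e:window}
\#(\Gamma\cap\sigma(U)h_L)\ll1+|L| .
\end{equation}
In the other direction, take a non-zero continuous $F\ge0$ with compact support in $\sigma(U)h_{(0,1)}$, and put $\phi(\Gamma g)=\sum_\gamma F(\gamma g)$. The horocycle through the identity coset is not periodic, so
\[
\#\Gamma_k\gg\int_{T_k}^{2T_k-1}\phi(\Gamma h_{-t})\dd t\gg T_k .
\]
Let $f_k(v)$ be the number of $\gamma\in\Gamma_k$ with $|\gamma e_1-v|<\delta_k$. Then $\int f_k\asymp p_k$. We claim that for $k\le k'$,
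\begin{equation}\label{e:pairs}
\#\{(\gamma,\gamma')\in\Gamma_k\times\Gamma_{k'}:|\gamma e_1-\gamma'e_1|<2\delta\}\ll TT'\delta^2+T .
\end{equation}
This gives $\int f_kf_{k'}\ll pp'+p'T/T'$, and the proposition follows from Remark~\ref{r:pz}.

Write such a pair as $\gamma=\sigma(w)h_t$, $\gamma'=\sigma(w')h_{t'}$. Then
\begin{equation}\label{e:zeta}
\zeta:=\gamma^{-1}\gamma'=h_{-t}\begin{pmatrix}\theta&0\\c&1/\theta\end{pmatrix}h_{t'},
\end{equation}
where $\theta=w_1'/w_1=1+O(\delta)$ and $c=\det(w,w')=O(\delta)$. The first column of $\zeta$ is $(a,c)$ with $a=\theta-tc$. If $c\ne0$, then $\zeta$ confines $t$ to an interval of length $O(\delta/|c|)$. By \eqref{e:window}, each $\zeta$ arises from $O(\min\{T,\delta/|c|\})$ pairs.

Let $Z(\epsilon)$ be the number of those $\zeta$ that arise and have $|c|\le\epsilon$. From \eqref{e:zeta},
\[
\|\Delta_{\sqrt T}^{-1}\,\zeta\,\Delta_{\sqrt{T'}}\|\ll\sqrt{T'/T}+|c|\sqrt{TT'} .
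\]
So (B) gives $Z(\epsilon)\ll\epsilon^2TT'$ for $\epsilon\ge1/(20T)$.

If $|c|\le1/(20T)$, then $a\in[1/2,2]$ and $\zeta=\sigma((a,c))h_s$ with $|s|\ll T'$. Suppose that the slopes $c/a$ of two such elements $\zeta_1,\zeta_2$ differ by at most $1/T'$. Then $\zeta_1^{-1}\zeta_2$ has the form \eqref{e:zeta}, with both times $O(T')$, with $\theta\asymp1$ and with lower left entry $O(1/T')$. Its conjugate $\Delta_{\sqrt{T'}}^{-1}\zeta_1^{-1}\zeta_2\Delta_{\sqrt{T'}}$ is therefore bounded, and (B) leaves $O(1)$ choices of $\zeta_2$ for each $\zeta_1$. Thus $Z(\epsilon)\ll1+\epsilon T'$ for $\epsilon\le1/(20T)$.

Summing over dyadic $\epsilon$, we bound the number of pairs by a constant times
\[
T\Bigl(1+\frac{\delta T'}T\Bigr)+\sum_{\delta/T\le\epsilon\le1/(20T)}(1+\epsilon T')\frac\delta\epsilon+\sum_{1/(20T)\le\epsilon\ll\delta}\epsilon^2TT'\frac\delta\epsilon .
\]
This is $O(T+\delta T'\log(1/\delta)+\delta^2TT')$. Since $p_k\ge k^{-2}$, we have $\log(1/\delta)\ll T\delta$, and \eqref{e:pairs} follows.
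\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fixed}]
(a) The argument for \eqref{e:window}, with the Iwasawa decomposition in place of $\sigma(w)h_t$, shows that only $O(T)$ elements with $\|\gamma\|\le T$ send $e_1$ into a given compact annulus about the origin. As $\sum2^k\psi(2^k)^2<\infty$, the first Borel--Cantelli lemma applies.

(b) We have
\begin{equation}\label{e:geo}
|\Delta_{\sqrt T}^{-1}\lambda|^2=\lambda_1^2/T+\lambda_2^2T .
\end{equation}
Suppose that $\Delta_{\sqrt T}$ had a short vector for all large real $T$. By uniqueness and continuity this vector would be independent of $T$, up to sign. Then $\lambda_2=0$, which is excluded. So the set $\mathcal K=\{k_1<k_2<\cdots\}$ of those $k$ with $H(\Delta_{\sqrt{T_k}})\le2$ is infinite.

Apply Proposition~\ref{p:fixed} with $\delta_{k_j}=(jT_{k_j})^{-1/2}$. The lower limit in (b) then vanishes on a set of positive measure. The set where it vanishes is $\Gamma$-invariant, so it has full measure. Together with (a), this gives $\omega(u,v)=1/2$.

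(c) For $T\ge1$ the right side of \eqref{e:geo} is at least $\max\{2|\lambda_1\lambda_2|,\lambda_2^2\}\gg|\lambda||\lambda_2|\gg1$. So we may take $\mathcal K=\mathbb N$. Choose $0=t_1<t_2<\cdots\to\infty$ so rapidly increasing that the non-increasing function
\[
\psi_1(t)=\psi(jt)/j\qquad(t_j<t\le t_{j+1})
\]
satisfies $\int^\infty\psi_1^2=\infty$. For each $C\ge1$ we have $C\psi_1(t/C)\le\psi(t)$ for large $t$.

Consider the set of $v$ for which there is a $C\ge1$ such that $|\gamma e_1-v|<C\psi_1(\|\gamma\|/C)$ has infinitely many solutions. It is $\Gamma$-invariant. It has positive measure, by Proposition~\ref{p:fixed} with $\delta_k=\psi_1(T_k)$. Hence it has full measure.
\end{proof}

\section{Discussion}

We close with some questions which the arguments above leave open.

\noindent (1) Suppose that $X$ is compact. Is $\hat\omega(u,v)=1/2$ for every $u\neq0$ and almost every $v$? The bound \eqref{e:pairs} has the right order of magnitude, but our route to the uniform exponent needs an asymptotic formula.

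\noindent (2) Are the balls in Theorem~\ref{t:map} also SBC? What happens if their centres are allowed to move?

\noindent (3) For a typical $u$, what is the infimum of $\omega(u,v)$ over all targets $v$? The null set in Corollary~\ref{c:exp} depends on $v$.

\noindent (4) Does the method give the optimal exponent for lattices in other groups of rank one, acting on the space of horospheres?

\subsection{Appendix: Properties (B) and (C)}

\begin{proof}[Proof of (B)]
If $H(g)\le H_0$, there is a compact neighbourhood $O$ of the identity, depending on $H_0$, for which the sets $\eta gO$ are pairwise disjoint. For the solutions $\eta$, the sets $g'^{-1}\eta gO$ lie in a ball $\{\|y\|\ll R\}$, whose volume is $O(R^2)$. This proves the second claim, and also the first if $g$ has no short vector.

Now let $\lambda$ be short for $g$, and put $\ell=g^{-1}\lambda$. For a non-cuspidal solution $\eta$, put $y=g'^{-1}\eta g$ and $m=y\ell$. Then $m\in g'^{-1}\Lambda$ and $1\le|m|\le R|\ell|$. By \eqref{e:shimizu}, two non-parallel vectors of $g'^{-1}\Lambda$ with lengths in $[Q,2Q]$ make an angle $\gg Q^{-2}$. So there are $O(Q^2)$ such vectors when $Q\ge1$.

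For given $m$, the element $\eta$ is determined up to the stabiliser of $\lambda$. Hence $y$ lies in a progression $y_0+jm\ell^\perp$, which has at most $1+2R/(|m||\ell|)\le3R/(|m||\ell|)$ terms of norm at most $R$. Summing over dyadic $Q$, the number of solutions is
\[
\ll\sum_{1\le Q\le R|\ell|}Q^2\frac R{Q|\ell|}\ll R^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of (C)]
Put $g=y_J$, $g'=y_{J'}$ and $\theta_1=\theta\sqrt{\rho'/\rho}$. A direct computation shows that $\eta$ is counted exactly when $g'^{-1}\eta g$ lies in the set $\mathcal B\subset G$ defined by
\[
b\in\sqrt{\rho\rho'}\,L,\qquad\alpha:=\frac{\theta_1-a}b\in[0,1),\qquad\alpha':=\frac{d-\theta_1^{-1}}b\in[0,1).
\]
In these coordinates Haar measure is $|b|\dd\alpha\dd\alpha'\dd b$, so $|\mathcal B|=\rho\rho'\int_L|b|\dd b$.

We have $\theta_1,\theta_1^{-1}\le2MR$ and $MR\ge1$. Thus on $\mathcal B$ we have $R\le|b|\le2R$ and $|a|,|d|\ll MR$, and $|c|=|ad-1|/|b|\ll M^2R$.

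Let $O_\epsilon=\{y\in G:\|y-1\|\le\epsilon\}$, which is closed under inversion, and let $\epsilon M^2$ be small. Multiplying an element of $\mathcal B$ on both sides by elements of $O_\epsilon$ changes its entries by $O(\epsilon M^2R)$. It therefore changes $\alpha$, $\alpha'$ and $b/R$ by $O(\epsilon M^2)$. Relaxing or tightening the three conditions by this amount, we obtain sets $\mathcal B^-\subset\mathcal B\subset\mathcal B^+$ with
\[
O_\epsilon\mathcal B^-O_\epsilon\subset\mathcal B,\qquad O_\epsilon\mathcal BO_\epsilon\subset\mathcal B^+,\qquad|\mathcal B^+\setminus\mathcal B^-|\ll\epsilon M^2R^2 .
\]
Also $|\mathcal B^+|\ll R^2$, and $\|y\|\gg\max\{1,R\}$ on $\mathcal B^+$.

Let $\beta$ be a smooth probability density supported in $O_\epsilon$, with $C^l$ norm $O(\epsilon^{-l-3})$. Put $\beta_g(\Gamma y)=\sum_\gamma\beta(g^{-1}\gamma y)$, so that $E(\beta_g)=1/V$. The number of non-zero terms is at most the number of $\eta$ with $\|g^{-1}\eta g\|\le4$. By (B) and \eqref{e:prog} this is $O(H(g)^2)$. Hence $\beta_g$ and $\beta_{g'}$ have $C^l$ norm $O(\epsilon^{-l-3}M^2)$. Unfolding gives
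\begin{multline*}
\sum_{\eta\in\Gamma}\iint1_{\mathcal B^\pm}(y_1^{-1}g'^{-1}\eta gy_2)\beta(y_1)\beta(y_2)\dd y_1\dd y_2\\
=V\int_{\mathcal B^\pm}\int_X\beta_{g'}(z)\beta_g(zy)\dd\mu(z)\dd y .
\end{multline*}
The left side is an upper bound for our count if the sign is $+$, and a lower bound if it is $-$. By (A), the count is therefore
\[
\frac{|\mathcal B|}V+O\bigl(\epsilon M^2R^2+\epsilon^{-2l-6}M^4R^2\max\{1,R\}^{-\tau}\bigr).
\]
We may assume that $\tau\le1$. Take $\kappa=\tau/(2l+7)$, and let $\epsilon$ be a small constant times $M^{-2}\max\{1,R\}^{-\kappa}$. The error is then $O(M^{4l+16}R^{2-\kappa})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} J.~S. Athreya and G.~A. Margulis, \emph{Logarithm laws for unipotent flows, I}, J. Mod. Dyn. 3 (2009).

\bibitem{CK} N. Chernov and D. Kleinbock, \emph{Dynamical Borel--Cantelli lemmas for Gibbs measures}, Israel J. Math. 122 (2001).

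\bibitem{DS} S.~G. Dani and J. Smillie, \emph{Uniform distribution of horocycle orbits for Fuchsian groups}, Duke Math. J. 51 (1984).

\bibitem{Do} D. Dolgopyat, \emph{Limit theorems for partially hyperbolic systems}, Trans. Amer. Math. Soc. 356 (2004).

\bibitem{EM} A. Eskin and C. McMullen, \emph{Mixing, counting, and equidistribution in Lie groups}, Duke Math. J. 71 (1993).

\bibitem{Fa} B. Fayad, \emph{Mixing in the absence of the shrinking target property}, Bull. London Math. Soc. 38 (2006).

\bibitem{Fu} H. Furstenberg, \emph{The unique ergodicity of the horocycle flow}, in: Lecture Notes in Math. 318, Springer, 1973.

\bibitem{GGN} A. Ghosh, A. Gorodnik and A. Nevo, \emph{Best possible rates of distribution of dense lattice orbits in homogeneous spaces}, J. Reine Angew. Math. 745 (2018).

\bibitem{Go} A. Good, \emph{Local analysis of Selberg's trace formula}, Lecture Notes in Math. 1040, Springer, 1983.

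\bibitem{HNPV} N. Haydn, M. Nicol, T. Persson and S. Vaienti, \emph{A note on Borel--Cantelli lemmas for non-uniformly hyperbolic dynamical systems}, Ergodic Theory Dynam. Systems 33 (2013).

\bibitem{Ke1} D. Kelmer, \emph{Approximation of points in the plane by generic lattice orbits}, J. Mod. Dyn. 11 (2017).

\bibitem{Ke2} D. Kelmer, \emph{Shrinking targets for discrete time flows on hyperbolic manifolds}, Geom. Funct. Anal. 27 (2017).

\bibitem{KY} D. Kelmer and S. Yu, \emph{Shrinking target problems for flows on homogeneous spaces}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem{KM} D. Kleinbock and G.~A. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem{LN} M. Laurent and A. Nogueira, \emph{Approximation to points in the plane by $\SL(2,\Z)$-orbits}, J. London Math. Soc. 85 (2012).

\bibitem{Le} F. Ledrappier, \emph{Distribution des orbites des r\'eseaux sur le plan r\'eel}, C. R. Acad. Sci. Paris S\'er. I 329 (1999).

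\bibitem{Ma} F. Maucourant, \emph{Dynamical Borel--Cantelli lemma for hyperbolic spaces}, Israel J. Math. 152 (2006).

\bibitem{MW} F. Maucourant and B. Weiss, \emph{Lattice actions on the plane revisited}, Geom. Dedicata 157 (2012).

\bibitem{No} A. Nogueira, \emph{Orbit distribution on $\R^2$ under the natural action of $\SL(2,\Z)$}, Indag. Math. 13 (2002).

\bibitem{Ph} W. Philipp, \emph{Some metrical theorems in number theory}, Pacific J. Math. 20 (1967).

\bibitem{Ra} M. Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).

\bibitem{Sh} H. Shimizu, \emph{On discontinuous groups operating on the product of the upper half planes}, Ann. of Math. 77 (1963).

\end{thebibliography}

\end{document}
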